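\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\l{\lambda}
\def\s{\sigma}
\def\D{\Delta}
\def\oG{\overline{G}}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\NN{\mathbb N}
\def\PP{\mathbb P}
\def\TT{\mathbb T}
\def\ft{\mathfrak t}
\def\fm{\mathfrak m}
\def\bt{\mathbf t}
\def\ch{\mathcal H}
\def\cm{\mathcal M}
\def\ct{\mathcal T}
\def\cy{\mathcal Y}
\def\ee{\mathrm e}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}

\begin{document}

\title[]{A mirror theorem for group compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

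\begin{abstract}
Let $G$ be a connected reductive group over $\CC$, and let $X$ be a smooth projective toroidal
compactification of $G$, for example the wonderful compactification of a semi-simple group of adjoint type.
We compute the equivariant genus zero Gromov--Witten theory of $X$. An explicit series, built from the fan of $X$
and two eigenfunctions of the quantum Toda lattice, lies on Givental's cone, and it equals the $J$-function when $X$ is Fano.
In the Fano case we deduce a presentation of the equivariant quantum cohomology, at generic parameters, by two coupled Toda lattices.
We also obtain a closed formula for the quantum period and a Laurent polynomial mirror.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a connected reductive group over $\CC$, with $G\times G$ acting by left and right translation.
By a {\it regular compactification} of $G$ we mean a smooth projective $G\times G$-variety $X$ which contains $G$ as an
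open orbit and is toroidal. The last condition says that the map from $G$ to its adjoint group extends to a morphism from $X$ to the
wonderful compactification of that group \cite{DP}. If $G$ is a torus, these are the smooth projective toric varieties.
If $G$ is semi-simple of adjoint type, the smallest one is the wonderful compactification $\oG$.

\subsection{}
De Concini and Procesi introduced these varieties to solve problems of enumerative geometry \cite{DP, DP2}, and
their classical intersection theory is well understood. Brion \cite{B} described the equivariant cohomology.
For opposite Borel subgroups $B$ and $B^-$, He and Lu \cite{HL} decided when a $B\times B$-orbit in $\oG$ meets a
$B^-\times B^-$-orbit, and showed that the non-empty intersections are transversal in their $G\times G$-orbits and form a partition of $\oG$.
This partition resembles that of a flag variety into open Richardson varieties; see also \cite{HX}. In particular, the
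complement of its open piece is an anticanonical divisor.

For flag varieties, the intersection theory of opposite Schubert varieties is the degree zero part of a theory
which counts rational curves, and this theory has a mirror. We look for the same picture for $X$. We ask for

1) the Gromov--Witten invariants of $X$,

2) the quantum cohomology ring of $X$ and its mirror.

For toric varieties the answer is Givental's mirror theorem \cite{G3}. For $G/B$ it is given by the Toda lattice, through the work of
Givental and Kim \cite{GK, K}, Braverman \cite{Bra} and Rietsch \cite{R}. For $\oG$, Brion and Fu \cite{BF} found the minimal rational curves.
Beyond special cases, such as projective spaces, quadrics and their blow-ups, we know of no computation of the Gromov--Witten
invariants of a regular compactification of a non-abelian group. In general $X$ is neither homogeneous nor a toric fibration, and its boundary divisors are not nef.

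\subsection{}\label{sec-results}
Our formula uses the following data. Let $T=B\cap B^-$, with Lie algebra $\ft$ and Weyl group $W$. Let $\D$ be the set of simple roots,
$Q^\vee$ the coroot lattice, and $Q^\vee_+$ the monoid generated by the simple coroots. Fix a $W$-invariant form $(\,,\,)$ on $\ft$ which is
positive definite on cocharacters.

For $\g\in Q^\vee$, define rational functions $A_\g(\l)$ of $\l\in\ft$ and a variable $z$ by $A_0=1$, $A_\g=0$ for $\g\notin Q^\vee_+$, and
\begin{equation}\label{eq-toda}
\bigl(2z(\l,\g)+z^2(\g,\g)\bigr)A_\g(\l)=\sum_{\a\in\D}(\a^\vee,\a^\vee)\,A_{\g-\a^\vee}(\l).
\end{equation}
These are the coefficients of the Whittaker series, an eigenfunction of the quantum Toda lattice. Put
\[
S_\g(\l,\mu)=\sum_{\g'+\g''=\g}A_{\g'}(\l)A_{\g''}(\mu),
\]
and for $n\in\ZZ$ put
\[
h_n(u)=\prod_{k=1}^n\frac1{u+kz}\quad(n\ge0),\qquad h_n(u)=\prod_{k=n+1}^0(u+kz)\quad(n<0).
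\]

The variety $X$ is given by a fan which subdivides the dominant chamber. Let $v_1,\dots,v_m$ be the primitive generators of its rays and
$D_1,\dots,D_m$ the corresponding boundary divisors. For $d\in H_2(X,\ZZ)$, set
\[
d_j=D_j\cdot d,\qquad \g(d)=\sum_j d_jv_j\in Q^\vee .
\]
The fixed points of $\TT=T\times T$ in $X$ are indexed by triples $p=(\s,w_1,w_2)$, where $\s$ is a maximal cone and $w_1,w_2\in W$.
Write the equivariant parameters as $(-a,b)\in\ft\times\ft$, and set $\l_p=w_1^{-1}a$ and $\mu_p=w_2^{-1}b$.
The equivariant class of $D_j$ restricts at $p$ to a linear form $D_j(p)$, and these forms are determined by
\begin{equation}\label{eq-Dp}
D_j(p)=0\;\;\mbox{if}\;\; v_j\notin\s,\qquad \sum_jD_j(p)\,v_j=\l_p+\mu_p .
\end{equation}
Let $I$ be the series with coefficients in the localized equivariant cohomology of $X$ whose restriction to $p$ is
\begin{equation}\label{eq-I}
I_p=\sum_{d\in H_2(X,\ZZ)}q^d\,S_{\g(d)}(\l_p,\mu_p)\prod_{j=1}^m h_{d_j}(D_j(p)).
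\end{equation}

We prove the following (see Theorem \ref{thm-main}, Corollary \ref{cor-fano}, Theorem \ref{thm-ring} and Corollary \ref{cor-period}).

1) For every regular compactification $X$, the series $I$ is a value of the big equivariant $J$-function of $X$. In other words, it defines a point of Givental's cone.

2) If $X$ is Fano, then $I$ is the small equivariant $J$-function. In particular, for the wonderful compactification in every type,
\begin{equation}\label{eq-wonderful}
J_{\oG}\big|_p=\sum_{\g\in Q^\vee_+}q^\g\,S_\g(\l_p,\mu_p)\prod_{\a\in\D}h_{\a(\g)}\bigl(\a(\l_p+\mu_p)\bigr).
\end{equation}

3) If $X$ is Fano, then after inverting the parameters, its equivariant small quantum cohomology is defined by the equations of two Toda lattices,
with momenta $\pi',\pi''\in\ft$ and common positions $y_\a$, together with
\[
\pi'+\pi''=\sum_jD_jv_j,\qquad y^{\g(d)}\prod_jD_j^{d_j}=q^d .
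\]

4) If $X$ is Fano, its quantum period is given by a closed formula, and it agrees with the period of an explicit Laurent polynomial in $\dim G$ variables.

By known reconstruction theorems, 1) determines all the equivariant Gromov--Witten invariants of $X$ (Remark \ref{rmk-all}).
When $G$ is a torus, 1) is the toric mirror theorem and 3) is Batyrev's presentation. We do not obtain a presentation
of the non-equivariant quantum cohomology ring.

\subsection{}
The proof uses Givental's method of fixed point localization \cite{G1}. All the fixed points lie in the closed orbits, which are
products of two flag varieties. For $\oG$, the series (\ref{eq-I}) is the hypergeometric modification of the $J$-function of the closed orbit by its normal bundle,
as in the work of Coates and Givental \cite{CG} and of Brown \cite{Bro}. The difficulty is that $X$ contains further invariant curves, which leave a closed orbit and come back to it.
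The new ingredient is a reflection identity for products of Whittaker series (Proposition \ref{prop-reflection}), which accounts exactly for these curves.

\subsection{}
Some further notation is used throughout. The unipotent radicals of $B$ and $B^-$ are $U$ and $U^-$, and $2\rho$ is the sum of the positive roots.
Characters of $T$ are written additively and regarded as linear forms on $\ft$. For a maximal cone $\s$ we write $j\in\s$ when $v_j\in\s$.
By (\ref{eq-toda}), $A_\g$ and $S_\g$ are homogeneous of degree $-2\rho(\g)$ and are $O(z^{-2\rho(\g)})$ as $z\to\infty$.
We have $h_n(0)=0$ for $n<0$, and, as rational functions of $u$ and $z$,
\begin{equation}\label{eq-cocycle}
h_n(u)=h_k(u)\,h_{n-k}(u+kz)=z^{-n}\frac{\Gamma(1+u/z)}{\Gamma(1+n+u/z)},\qquad n,k\in\ZZ .
\end{equation}

\section{Invariant curves in $X$}\label{sec-curves}

\subsection{}\label{sec-structure}
We recall the structure of $X$ from \cite[$\S$3.1]{B} and \cite[$\S$6.2]{BK}. For each maximal cone $\s$, the $v_j$ with $j\in\s$ form a basis of the cocharacter lattice.
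Let $(\chi_j)_{j\in\s}$ be the dual basis. For $\a\in\D$, let $E_\a$ be the closure of $B^-s_\a B$ in $X$.

1) Let $X_\s$ be the complement in $X$ of the divisors $E_\a$ $(\a\in\D)$ and $D_j$ $(j\notin\s)$. The action gives an isomorphism
$U^-\times\mathbb A_\s\times U\to X_\s$. Here $\mathbb A_\s\supset T$ is the affine space whose coordinates are the characters $-\chi_j$, and $D_j\cap X_\s$ is the zero set of the $j$-th coordinate.
Let $p_\s$ be the origin of $\mathbb A_\s$.

2) The closure of $T$ in $X$ is a smooth toric variety whose maximal cones are the $w\s$, $w\in W$. Its fixed point corresponding to $w\s$ is $(w,w)p_\s$.

3) The closed $G\times G$-orbits are the orbits of the points $p_\s$, and each is isomorphic to $G/B\times G/B^-$. They contain all the $\TT$-fixed points.

We identify $(\s,w_1,w_2)$ with the fixed point $p=(w_1,w_2)p_\s$. By 1), the tangent weights at $p$ are
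\begin{equation}\label{eq-weights}
\b(\l_p),\quad\b(\mu_p)\quad(\b>0),\qquad \chi_j(\l_p+\mu_p)\quad(j\in\s).
\end{equation}
They are pairwise linearly independent, and those in the last family are the $D_j(p)$. This gives (\ref{eq-Dp}).
Their sum is $\sum_j(2\rho(v_j)+1)D_j(p)$, so
\begin{equation}\label{eq-c1}
c_1(X)\cdot d=2\rho(\g(d))+\sum_jd_j .
\end{equation}

\subsection{}
For a smooth projective variety $Y$, let $H_2(Y)_+$ be the set of integral classes in the closed cone of curves.

\begin{lem}\label{lem-H2}
For each maximal cone $\s$, the map $d\mapsto(\g(d),(d_j)_{j\notin\s})$ is an isomorphism from $H_2(X,\ZZ)$ onto $Q^\vee\times\prod_{j\notin\s}\ZZ$.
The preimage $M_\s$ of $Q^\vee_+\times\prod_{j\notin\s}\NN$ is contained in $H_2(X)_+$.
\end{lem}

{\bf Proof.} Since $X_\s$ is an affine space, the $E_\a$ and the $D_j$ with $j\notin\s$ form a basis of ${\rm Pic}(X)$.
The Bia\l ynicki-Birula decomposition paves $X$ by affine spaces, so $H_2(X,\ZZ)$ is the dual of ${\rm Pic}(X)$.
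A character $\chi$ of $T$ defines a function on $U^-TU$, and the divisor of this function gives
$\sum_j\chi(v_j)D_j\sim\sum_\a\chi(\a^\vee)E_\a$. Hence $\g(d)=\sum_\a(E_\a\cdot d)\a^\vee$, which proves the first statement.

A very ample line bundle has a $\TT$-eigensection which does not vanish at $p_\s$. By (\ref{eq-weights}), some one-parameter subgroup of $\TT$ contracts $X_\s$ to $p_\s$,
so this section has no zero on $X_\s$. Thus every ample class is a non-negative combination of the above basis, and it is non-negative on $M_\s$. \qed

\subsection{}
The next statement is essentially contained in \cite[$\S$3.1]{B}.

\begin{prop}\label{prop-curves}
Let $p=(\s,w_1,w_2)$. Each tangent weight $\chi$ at $p$ is the tangent weight of a unique $\TT$-invariant curve $C\cong\PP^1$ through $p$. Let $p'$ be the other fixed point of $C$.
Exactly one of the following holds.

1) $\chi=\b(\l_p)$, $p'=(\s,w_1s_\b,w_2)$, and $\g(C)=\b^\vee$.

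2) $\chi=\b(\mu_p)$, $p'=(\s,w_1,w_2s_\b)$, and $\g(C)=\b^\vee$.

3) $\chi=D_i(p)$ with $i\in\s$, and the facet of $\s$ opposite to $v_i$ is a facet of a second maximal cone $\s'$ of the fan. Then $p'=(\s',w_1,w_2)$ and $\g(C)=0$.

4) $\chi=D_i(p)$ with $i\in\s$, and this facet lies in $\ker\a$ for some $\a\in\D$. Then $\a=r\chi_i$ with $r=\a(v_i)\ge1$. Moreover
$p'=(\s,w_1s_\a,w_2s_\a)$, $\g(C)=r\a^\vee$, $D_i(p')=-\chi$, and $D_i\cdot C=2$.
\end{prop}

{\bf Proof.} After a translation we may assume that $p=p_\s$. The weights are pairwise independent, so the invariant curves through $p$ are the closures of the coordinate axes of $X_\s$.
Those in $U^-$ and $U$ are the usual invariant curves in the two flag varieties. Those in $\mathbb A_\s$ lie in the closure of $T$, and they lead to the fixed point of the adjacent cone,
which is $\s'$ in case 3) and $s_\a\s$ in case 4). By localization on $C$,
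\begin{equation}\label{eq-loc}
D_j(p)-D_j(p')=(D_j\cdot C)\,\chi .
\end{equation}
With (\ref{eq-Dp}) this gives $(\l_p+\mu_p)-(\l_{p'}+\mu_{p'})=\chi\,\g(C)$, and the values of $\g(C)$ follow.
In case 4), $\chi_i\circ s_\a=-\chi_i$, so $D_i(p')=-\chi$ and $D_i\cdot C=2$. \qed

\section{$J$-functions and localization}\label{sec-J}

\subsection{}
In this section $Y$ is a smooth projective variety with an action of a torus $\TT$. We assume that there are finitely many fixed points and that the tangent weights at each of them are pairwise linearly independent.
Let $K$ be the fraction field of $H^*_\TT({\rm pt},\CC)$, and let $\Lambda$ be the ring of formal series $\sum c_dq^d$ with $c_d\in K$ and $d\in H_2(Y)_+$.
A class in $H=H^*_\TT(Y)\otimes K$ is the same as a collection of elements of $K$ indexed by the fixed points.

For $\bt(z)=\sum_{d\ne0}\bt_d(z)q^d$ with $\bt_d\in H[z]$, the big $J$-function is
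\[
J_Y(\bt)=1+\frac{\bt(-z)}z+\sum_{d,n}\frac{q^d}{n!}\,({\rm ev}_0)_*\left(\frac{\prod_{i=1}^n{\rm ev}_i^*\,\bt(\psi_i)}{z(z-\psi_0)}\cap[\overline M_{0,n+1}(Y,d)]^{\rm vir}\right),
\]
where the sum is over $d\neq0$ or $n\ge2$. After multiplication by $z$ and a change of the sign of $z$, these series are the points of Givental's cone. The small $J$-function is $J_Y=J_Y(0)$.

\subsection{}\label{sec-R}
Let $C$ be an invariant curve from $p$ to $p'$ with tangent weight $\chi$ at $p$. Let $k\ge1$ and $z_0=-\chi/k$.
Choose a bijection $u\mapsto u'$ from the normal weights of $C$ at $p$ to those at $p'$ such that $u-u'=m_u\chi$ with $m_u\in\ZZ$.
A splitting of the normal bundle gives such a bijection. Put
\begin{equation}\label{eq-R}
R_Y(p,C,k)=\Res_{z=z_0}\bigl(h_k(0)h_k(\chi)\bigr)\cdot\prod_uh_{km_u}(u)\big|_{z=z_0}.
\end{equation}
By (\ref{eq-cocycle}), the factor indexed by $u$ is $z_0^{-km_u}\Gamma(1+u/z_0)/\Gamma(1+u'/z_0)$. So $R_Y(p,C,k)$ does not depend on the bijection.

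\begin{dfn}
{\em Let $F$ be a family of series $F_p=\sum_{d\in H_2(Y)_+}F_{p,d}\,q^d$, indexed by the fixed points, with $F_{p,d}\in K(z)$ and $F_{p,0}=1$. Put $F_{p,d}=0$ for $d\notin H_2(Y)_+$.

1) $F$ is {\it recursive} if, apart from $0$ and $\infty$, the poles of $F_{p,d}$ are simple and lie among the points $z_0=-\chi/k$ above, and
\begin{equation}\label{eq-rec}
\Res_{z=z_0}F_{p,d}=R_Y(p,C,k)\,F_{p',\,d-k[C]}(z_0).
\end{equation}

2) $F$ is {\it tame} if every coefficient of every $z\log F_p$ is regular at $z=0$.}
\end{dfn}

For a tame series $F_p$, put
\[
P(F_p)=(z\theta\log F_p)|_{z=0}\in H_2(Y,\ZZ)\otimes\Lambda,\qquad\mbox{where}\quad\theta q^d=d\,q^d .
\]

\begin{thm}[Givental]\label{thm-givental}
1) For every $\bt$, the restrictions of $J_Y(\bt)$ to the fixed points form a recursive and tame family.

2) For every fixed point $p$, the small quantum cohomology of $Y$ has a character $\phi_p$ with values in $\Lambda$ such that
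$\phi_p(D)=D(p)+D\cdot P(J_Y|_p)$ for all $D\in H^2_\TT(Y)$.
\end{thm}

See \cite{G1, G4}. For the form with descendant inputs, see \cite[Theorem 2]{Bro} and \cite[Theorem 41]{CCIT} for toric targets, and \cite[$\S$3]{FL} for general torus actions.
In these papers the condition at $z=0$ says that the expansion of $F_p$ lies on the twisted cone of a point. By \cite{CG}, such a series is $\ee^{u/z}$ times a power series in $z$, so it is tame.

\subsection{}
The converse of Theorem \ref{thm-givental}, 1) is a form of Givental's uniqueness lemma. We include the short proof.

\begin{lem}\label{lem-unique}
Let $F$ be recursive and tame, and let $z+\bt(-z)$ be the polynomial part of $zF$ at $z=\infty$. Then $F=J_Y(\bt)$.
\end{lem}

{\bf Proof.} Put $F'=J_Y(\bt)$. Then $F_{p,d}-F'_{p,d}=O(z^{-2})$ as $z\to\infty$, for all $p$ and $d$. Order the classes $d$ by their degree with respect to an ample class,
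and suppose that $F$ and $F'$ agree in all degrees smaller than that of $d$. Let $\delta=F_{p,d}-F'_{p,d}$. By (\ref{eq-rec}), $\delta$ has no finite pole other than $0$.
It is also the coefficient of $q^d$ in $\log F_p-\log F'_p$, so $z\delta$ is regular at $0$. Hence $z\delta$ is a polynomial which vanishes at infinity, and $\delta=0$. \qed

\subsection{}
Take $Y=G/B$ with the action of $T$. Then $H_2(Y,\ZZ)=Q^\vee$, and we write $y^\g$ for the Novikov variables and $y_\a=y^{\a^\vee}$.
There is a $\ft$-valued equivariant class $\pi$ of degree two whose restriction to the fixed point $w$ is $\l=w^{-1}a$. The tangent weights at $w$ are the $\b(\l)$, $\b>0$.

Let $\ct_1(\pi,y),\dots,\ct_n(\pi,y)$, where $n=\dim T$, be the integrals of the classical Toda lattice of the Langlands dual group.
They are polynomials, and the $\ct_l(\pi,0)$ generate $\CC[\ft]^W$. We normalize $y$ so that the Hamiltonian is $(\pi,\pi)-\sum_\a(\a^\vee,\a^\vee)y_\a$.

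\begin{thm}[Kim \cite{K}; see also \cite{GK, Bra}]\label{thm-kim}
1) The restriction of $J_{G/B}$ to $w$ is $\sum_\g A_\g(\l)\,y^\g$.

2) The equivariant small quantum cohomology of $G/B$ is generated by the coordinates of $\pi$, with the relations $\ct_l(\pi,y)=\ct_l(a,0)$ for $1\le l\le n$.
\end{thm}

We shall use two consequences of Theorems \ref{thm-givental} and \ref{thm-kim}. First, the series $\sum A_\g(\l)y^\g$ are recursive and tame. In particular,
the finite non-zero poles of $A_\g(\l)$ are simple and lie among the points $-\b(\l)/k$. Second, the equations in 2) have exactly $|W|$ solutions, namely
\begin{equation}\label{eq-pi}
\pi_\l(y)=\l+P\Bigl(\sum_\g A_\g(\l)y^\g\Bigr),\qquad\l\in Wa .
\end{equation}

\section{Products of Whittaker series}\label{sec-whittaker}

\subsection{}
Fix $\a\in\D$ and put $s=s_\a$. This section is devoted to the following identity.

\begin{prop}\label{prop-reflection}
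Let $n\ge1$, and let $\g\in Q^\vee$ satisfy $\a(\g)\ge n$. Then, as rational functions on the hyperplane $\a(\l+\mu)=-nz$,
\[
S_\g(\l,\mu)=h_n(\a(\l))\,h_n(\a(\mu))\,S_{\g-n\a^\vee}(s\l,s\mu).
\]
\end{prop}

Both sides are homogeneous of the same degree, so we put $z=1$ for the rest of the section. The plan is to expand a Whittaker series in Bessel series attached to $\a$,
and then to use the classical formula for a product of two Bessel series. For the series solutions of the Toda lattice, and reduction to rank one, compare \cite{Ha}.

\subsection{}
We work with formal series in symbols $\ee^\xi$, $\xi\in\ft$, where $\ee^\xi\ee^{\xi'}=\ee^{\xi+\xi'}$. Define operators by
\[
\ch_\a\,\ee^\xi=(\xi,\xi)\,\ee^\xi-(\a^\vee,\a^\vee)\,\ee^{\xi+\a^\vee},\qquad
\ch=\ch_\a-\sum_{\b\in\D,\,\b\ne\a}(\b^\vee,\b^\vee)\,\ee^{\b^\vee}.
\]
For $\nu\in\ft$ with $\a(\nu)\notin\ZZ$, let
\[
B_\nu=\sum_{k\ge0}\frac{\ee^{\nu+k\a^\vee}}{k!\,\Gamma(\a(\nu)+k+1)} .
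\]
These series are linearly independent, since their lowest exponents are distinct. Let $\iota$ be the linear map of their span given by $\iota(B_\nu)=B_{s\nu}$.

\begin{lem}\label{lem-commute}
The operator $\ch_\a$, and multiplication by $\ee^{\b^\vee}$ for $\b\in\D$, $\b\neq\a$, preserve the span of the $B_\nu$ and commute with $\iota$.
\end{lem}

{\bf Proof.} Comparing coefficients, one finds
\[
\ch_\a B_\nu=(\nu,\nu)B_\nu,\qquad \ee^{-\a^\vee/2}B_\nu=\frac{B_{\nu-\a^\vee/2}-B_{\nu+\a^\vee/2}}{\a(\nu)},
\]
and $\ee^\eta B_\nu=B_{\nu+\eta}$ if $\a(\eta)=0$. Each of these three operators commutes with $\iota$. For the second one, note that replacing $\nu$ by $s\nu$ changes the sign of the denominator,
while $s$ exchanges $\pm\a^\vee/2$. Finally, $\b^\vee=\eta-c\,\a^\vee/2$ with $\a(\eta)=0$ and $c=-\a(\b^\vee)\in\NN$. \qed

\subsection{}
Call $\l\in\ft$ {\it generic} if $\a(\l)\notin\ZZ$ and $(\l+\g,\l+\g)\ne(\l,\l)$ for all non-zero $\g\in Q^\vee$. Then $s\l$ is generic as well. For such $\l$, put
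\[
\Psi_\l=\frac1{\Gamma(1+\a(\l))}\sum_\g A_\g(\l)\,\ee^{\l+\g}.
\]
Equation (\ref{eq-toda}) says that $\ch\Psi_\l=(\l,\l)\Psi_\l$.

The {\it level} of $\l+\sum_{\b\in\D}n_\b\b^\vee\in\l+Q^\vee$ is $\sum_{\b\ne\a}n_\b$. Let $\cm_\l$ be the space of sums $\sum_{l\ge0}\varphi_l$, where $\varphi_l$ is a finite linear combination of series
$B_\nu$ with $\nu\in\l+Q^\vee$ of level $l$. By Lemma \ref{lem-commute}, $\ch$ preserves $\cm_\l$, and $\iota$ extends to a map $\cm_\l\to\cm_{s\l}$ which preserves levels and commutes with $\ch$.

\begin{lem}\label{lem-expand}
For generic $\l$, one has $\Psi_\l\in\cm_\l$ and $\iota(\Psi_\l)=\Psi_{s\l}$.
\end{lem}

{\bf Proof.} The operator $\ch-\ch_\a$ raises the level by one. Since $\l$ is generic, $\ch_\a-(\l,\l)$ is invertible on the span of the $B_\nu$ of any given positive level.
So there is a unique $\varphi\in\cm_\l$ with $\varphi_0=B_\l$ and $\ch\varphi=(\l,\l)\varphi$.

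The series $\varphi-\Psi_\l$ satisfies the same equation, and its coefficient of $\ee^\l$ is zero. In each level, its support lies in finitely many half-lines $\nu+\NN\a^\vee$.
If it were non-zero, we could choose $\xi$ of minimal level in its support such that $\xi-\a^\vee$ is not in the support.
The coefficient of $\ee^\xi$ in the equation would give $(\xi,\xi)=(\l,\l)$, hence $\xi=\l$, a contradiction. Thus $\varphi=\Psi_\l$.

Now $\iota(\varphi)\in\cm_{s\l}$ is an eigenvector of $\ch$ with eigenvalue $(s\l,s\l)$, and its part of level zero is $B_{s\l}$. By the same argument it equals $\Psi_{s\l}$. \qed

\begin{lem}\label{lem-bessel}
Suppose that $\a(\nu)$ and $\a(\nu')$ are not integers and that their sum is an integer. If $\a(\xi)\in\NN$, then $\ee^\xi$ has the same coefficient in $B_\nu B_{\nu'}$ and in $B_{s\nu}B_{s\nu'}$.
\end{lem}

{\bf Proof.} Put $u=\a(\nu)$, $u'=\a(\nu')$ and $c=\a(\xi)$. Both coefficients vanish unless $\xi=\nu+\nu'+k\a^\vee$ with $k\in\ZZ$. In that case $c=u+u'+2k$.
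By Vandermonde's identity, the coefficient in $B_\nu B_{\nu'}$ is
\[
\frac{\sum_{l=0}^k\binom{u+k}{k-l}\binom{u'+k}{l}}{\Gamma(u+k+1)\,\Gamma(u'+k+1)}=\frac{\binom ck}{\Gamma(u+k+1)\,\Gamma(u'+k+1)},
\]
where $\binom ck=0$ for $k<0$. Passing to $(s\nu,s\nu')$ replaces $(u,u',k)$ by $(-u,-u',c-k)$. This exchanges $u+k$ and $u'+k$.
Since $c\in\NN$, we also have $\binom c{c-k}=\binom ck$. \qed

\subsection{}
{\bf Proof of Proposition \ref{prop-reflection}.} The pairs of generic elements are Zariski dense in the hyperplane $\a(\l+\mu)=-n$, so we may assume that $\l$ and $\mu$ are generic. Let
\[
\xi=\l+\mu+\g=s\l+s\mu+(\g-n\a^\vee).
\]
Then $\a(\xi)=\a(\g)-n\in\NN$. Expand $\Psi_\l$ and $\Psi_\mu$ in the series $B_\nu$ by Lemma \ref{lem-expand}. Only finitely many products $B_\nu B_{\nu'}$ contribute to the coefficient of $\ee^\xi$ in $\Psi_\l\Psi_\mu$,
and Lemma \ref{lem-bessel} applies to each of them. So $\ee^\xi$ has the same coefficient in $\Psi_\l\Psi_\mu$ and in $\Psi_{s\l}\Psi_{s\mu}$. With $u=\a(\l)$ and $u'=\a(\mu)$, this reads
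\[
\frac{S_\g(\l,\mu)}{\Gamma(1+u)\,\Gamma(1+u')}=\frac{S_{\g-n\a^\vee}(s\l,s\mu)}{\Gamma(1-u)\,\Gamma(1-u')} .
\]
Since $-u'=u+n$, we have $\Gamma(1+u)/\Gamma(1-u')=h_n(u)$, and likewise $\Gamma(1+u')/\Gamma(1-u)=h_n(u')$. \qed

\section{The mirror theorem}\label{sec-mirror}

\subsection{}
We return to a regular compactification $X$ and the series $I$ of (\ref{eq-I}). Let $I_{p,d}$ be the coefficient of $q^d$ in $I_p$.
For $p=(\s,w_1,w_2)$ it vanishes unless $d\in M_\s$. So by Lemma \ref{lem-H2}, $I_p$ is supported on $H_2(X)_+$. Also $I_{p,0}=1$.

\begin{prop}\label{prop-tame}
The family $I$ is tame.
\end{prop}

{\bf Proof.} Identify $q^d$, for $d\in M_\s$, with the monomial $y^{\g(d)}\prod_{j\notin\s}t_j^{d_j}$ in independent variables $y_\a$ and $t_j$. The series
\begin{equation}\label{eq-F}
F=\Bigl(\sum_\g A_\g(\l_p)y^\g\Bigr)\Bigl(\sum_\g A_\g(\mu_p)y^\g\Bigr)\exp\Bigl(\sum_{j\notin\s}t_j/z\Bigr)
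\end{equation}
is a product of tame series, so it is tame. We obtain $I_p$ by multiplying the coefficient of $q^d$ in $F$ by $\prod_{j\in\s}h_{d_j}(D_j(p))$.
The $D_j(p)$ with $j\in\s$ are non-zero, so Lemma \ref{lem-tame} in the Appendix applies. \qed

\begin{prop}\label{prop-recursive}
The family $I$ is recursive.
\end{prop}

{\bf Proof.} The finite non-zero poles of $A_{\g'}(\l_p)$, $A_{\g''}(\mu_p)$ and $h_{d_j}(D_j(p))$ are simple, and they lie at the points $-\chi/k$, where $\chi$ is respectively
$\b(\l_p)$, $\b(\mu_p)$ and $D_j(p)$. These weights are pairwise independent, so $I_{p,d}$ has only the permitted poles.

Fix $C$, $p'$, $\chi$, $k$ and $z_0$ as in $\S$\ref{sec-R}. Let $d\in H_2(X,\ZZ)$, and put $d'=d-k[C]$ and $c_j=D_j\cdot C$. In what follows, residues are taken at $z_0$ and all other factors are evaluated at $z_0$.
By (\ref{eq-loc}), $D_j(p')=D_j(p)+kc_jz_0$. Call $j$ {\it ordinary} if $D_j(p)\ne\chi$ and $D_j(p')\neq-\chi$. For such $j$, either $D_j(p)=D_j(p')=0$ and $c_j=0$,
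or $D_j(p)$ and $D_j(p')$ are normal weights of $C$. In both cases (\ref{eq-cocycle}) gives
\begin{equation}\label{eq-ordinary}
h_{d_j}(D_j(p))=h_{kc_j}(D_j(p))\,h_{d'_j}(D_j(p')),
\end{equation}
with all factors regular at $z_0$. Let $N$ be the product of the $h_{kc_j}(D_j(p))$ over the ordinary $j$. It is the contribution to (\ref{eq-R}) of those normal weights of $C$ which have the form $D_j(p)$.
Again by (\ref{eq-cocycle}), for all $n\in\ZZ$,
\begin{equation}\label{eq-special}
\Res h_n(\chi)=\bigl(\Res h_k(\chi)\bigr)\,h_{n-k}(0),\qquad h_n(0)=h_k(0)\,h_{n-k}(-\chi).
\end{equation}
Write $R_0=\Res\bigl(h_k(0)h_k(\chi)\bigr)$. We check (\ref{eq-rec}) in the four cases of Proposition \ref{prop-curves}.

{\it Cases 1) and 2).} By symmetry it suffices to treat 1). Every $j$ is ordinary. The weights coming from the second flag variety are the same at $p$ and at $p'$, so they contribute $1$ to (\ref{eq-R}).
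Hence $R_X(p,C,k)=R_{G/B}\,N$, where $R_{G/B}$ is the coefficient (\ref{eq-R}) for $C$ as a curve in the first flag variety. The recursion for $G/B$ gives
\[
\Res S_{\g(d)}(\l_p,\mu_p)=R_{G/B}\,S_{\g(d)-k\b^\vee}(s_\b\l_p,\mu_p)=R_{G/B}\,S_{\g(d')}(\l_{p'},\mu_{p'}).
\]
Multiplying by the equations (\ref{eq-ordinary}), we get (\ref{eq-rec}).

{\it Case 3).} Here $(\l_{p'},\mu_{p'})=(\l_p,\mu_p)$ and $\g(d')=\g(d)$. So $I_{p,d}$ and $I_{p',d'}$ have the same factor $S$, which is regular at $z_0$, and $R_X(p,C,k)=R_0N$.
The indices which are not ordinary are $i$ and the index $i'$ which lies in $\s'$ but not in $\s$. They satisfy
\[
D_i(p)=\chi,\quad D_i(p')=0,\quad D_{i'}(p)=0,\quad D_{i'}(p')=-\chi,\quad c_i=c_{i'}=1 .
\]
Apply the first formula in (\ref{eq-special}) with $n=d_i$ and the second with $n=d_{i'}$. Together with (\ref{eq-ordinary}), they give (\ref{eq-rec}).

{\it Case 4).} Put $s=s_\a$, so that $(\l_{p'},\mu_{p'})=(s\l_p,s\mu_p)$ and $\a(\l_p+\mu_p)=r\chi$. The reflection $s$ permutes the positive roots other than $\a$.
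So the weights $\b(\l_p)$ and $\b(\mu_p)$ with $\b\ne\a$ also occur at $p'$, and they contribute $1$ to (\ref{eq-R}).
The weights $\a(\l_p)$ and $\a(\mu_p)$ can be matched with
\[
\a(s\mu_p)=\a(\l_p)-r\chi\qquad\mbox{and}\qquad\a(s\l_p)=\a(\mu_p)-r\chi .
\]
Therefore
\begin{equation}\label{eq-R4}
R_X(p,C,k)=R_0\,N\,h_{rk}(\a(\l_p))\,h_{rk}(\a(\mu_p)).
\end{equation}
The only index which is not ordinary is $i$, and $d_i'=d_i-2k$. Using the two formulas in (\ref{eq-special}) in turn, we get
\begin{equation}\label{eq-res4}
\Res h_{d_i}(D_i(p))=R_0\,h_{d_i'}(D_i(p')),
\end{equation}
and both sides vanish if $d_i<k$. Moreover $d_j'=d_j$ for $j\notin\s$, and the factors $S$ in $I_{p,d}$ and $I_{p',d'}$ are regular at $z_0$.
Hence both sides of (\ref{eq-rec}) vanish unless $d_i\ge k$ and $d_j\ge0$ for all $j\notin\s$.

Assume that these inequalities hold. All the $v_j$ are dominant, and $\a(v_j)=0$ for $j\in\s$, $j\ne i$. So
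\[
\a(\g(d))=rd_i+\sum_{j\notin\s}d_j\,\a(v_j)\ge rk .
\]
Since $\a(\l_p+\mu_p)=-rkz_0$, Proposition \ref{prop-reflection} applies with $n=rk$. It gives
\[
S_{\g(d)}(\l_p,\mu_p)=h_{rk}(\a(\l_p))\,h_{rk}(\a(\mu_p))\,S_{\g(d')}(\l_{p'},\mu_{p'}).
\]
Multiply this by (\ref{eq-res4}) and by the equations (\ref{eq-ordinary}). By (\ref{eq-R4}), the result is (\ref{eq-rec}). \qed

\subsection{}
Propositions \ref{prop-tame} and \ref{prop-recursive} and Lemma \ref{lem-unique} now give our main result.

\begin{thm}\label{thm-main}
Let $X$ be a regular compactification of a connected reductive group. Let $z+\bt(-z)$ be the polynomial part of $zI$ at $z=\infty$. Then
\[
I=J_X(\bt).
\]
\end{thm}

\begin{cor}\label{cor-fano}
If $X$ is Fano, then $J_X=I$. In particular, (\ref{eq-wonderful}) holds for every semi-simple group $G$ of adjoint type.
\end{cor}

{\bf Proof.} Let $d\neq0$ be such that $I_{p,d}\ne0$, and let $e$ be the number of $j$ with $d_j<0$. As $z\to\infty$, $h_n(u)$ is $O(z^{-n})$ for $n\ge0$ and $O(z^{-n-1})$ for $n<0$.
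By (\ref{eq-c1}),
\[
I_{p,d}=O\bigl(z^{-c_1(X)\cdot d-e}\bigr).
\]
Since $X$ is Fano and $d\in H_2(X)_+$, we have $c_1(X)\cdot d\ge1$. Suppose that $e=0$. If $\g(d)\neq0$, then $2\rho(\g(d))\ge2$. If $\g(d)=0$, then $\sum d_j\ge2$, because no $v_j$ is zero.
So $c_1(X)\cdot d+e\ge2$ in all cases, and $\bt=0$.

The variety $\oG$ is Fano. Its fan has a single maximal cone, spanned by the fundamental coweights. So $\g$ identifies $H_2(\oG,\ZZ)$ with $Q^\vee$, and (\ref{eq-I}) becomes (\ref{eq-wonderful}). \qed

\begin{rmk}\label{rmk-all}
{\em The classes $D_j$ separate the fixed points, so they generate $H^*_\TT(X)\otimes K$. For a cohomology ring generated by divisors, one point of Givental's cone determines the whole cone, by the explicit procedure of \cite{G6}.
Since the fixed points and the invariant curves are isolated, the invariants of higher genus are then given by Givental's formula \cite{G5}.
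The non-equivariant invariants are specializations of the equivariant ones.}
\end{rmk}

\begin{ex}
{\em Let $G$ have type $A_1$, and put $u=\a(\l_p)$ and $u'=\a(\mu_p)$. The computation in Lemma \ref{lem-bessel} gives
\[
S_{n\a^\vee}=\frac{h_n(0)\,h_n(u)\,h_n(u')\,h_n(u+u')}{h_{2n}(u+u')} .
\]
For $G=PGL_2$ we multiply by $h_{2n}(u+u')$ and obtain the $J$-function of $X=\PP^3$. For $G=SL_2$ we multiply by $h_n((u+u')/2)$ and obtain that of the three-dimensional quadric.}
\end{ex}

\section{Quantum cohomology and periods}\label{sec-consequences}

\subsection{}
In this section $X$ is Fano. Its small quantum product is then polynomial in $q$. The $G\times G$-equivariant small quantum cohomology $QH$ is a free module over
$\CC[a]^W\otimes\CC[b]^W\otimes\CC[H_2(X)_+]$, and its rank is the number of $\TT$-fixed points. Let $L$ be the fraction field of this base ring.

\begin{thm}\label{thm-ring}
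The algebra $QH\otimes L$ is generated over $L$ by the coordinates of two vectors $\pi',\pi''\in\ft$, by elements $y_\a^{\pm1}$ $(\a\in\D)$, and by the boundary classes $D_j^{\pm1}$, with the defining relations
\begin{align}
\label{eq-rel1}&\ct_l(\pi',y)=\ct_l(a,0),\qquad\ct_l(\pi'',y)=\ct_l(b,0)\qquad(1\le l\le n),\\
\label{eq-rel2}&\pi'+\pi''=\sum_jD_jv_j,\\
\label{eq-rel3}&y^{\g(d)}\prod_jD_j^{d_j}=q^d\qquad(d\in H_2(X,\ZZ)).
\end{align}
It is a field, purely transcendental over $\CC$.
\end{thm}

{\bf Proof.} Let $\Omega\supset L$ be the fraction field of $\Lambda$, and let $p=(\s,w_1,w_2)$. We first show that the values $\hat D_j=\phi_p(D_j)$ extend to a solution of the relations in $\Omega$.
By Corollary \ref{cor-fano} and Theorem \ref{thm-givental}, we have $\hat D_j=D_j(p)+D_j\cdot P(I_p)$. In the coordinates of Lemma \ref{lem-H2}, the series $F$ of (\ref{eq-F}) satisfies
\[
P(F)=\bigl(\pi_{\l_p}(y)+\pi_{\mu_p}(y)-\l_p-\mu_p,\;(t_j)_{j\notin\s}\bigr),
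\]
by (\ref{eq-pi}). By Lemma \ref{lem-tame} in the Appendix, $P(I_p)$ is the value of $P(F)$ at the point $(\hat y,\hat t)$ defined by
\[
\hat y^{\g(d)}\prod_{j\notin\s}\hat t_j^{\,d_j}=q^d\prod_{j\in\s}\hat D_j^{-d_j}.
\]
Hence $\hat D_j=\hat t_j$ for $j\notin\s$, and $\sum_j\hat D_jv_j=\pi_{\l_p}(\hat y)+\pi_{\mu_p}(\hat y)$ by (\ref{eq-Dp}).
So $\pi_{\l_p}(\hat y)$, $\pi_{\mu_p}(\hat y)$, $\hat y$ and $\hat D$ solve (\ref{eq-rel1})--(\ref{eq-rel3}). The $\hat y_\a$ and the $\hat D_j$ are non-zero.

Let $\cy$ be the variety of all $(\pi',\pi'',y,D)$ which satisfy (\ref{eq-rel2}) and have all $y_\a$ and $D_j$ non-zero. It is the product of $\ft$ and a torus, and has dimension $n+|\D|+m$.
The left hand sides of (\ref{eq-rel1}) and (\ref{eq-rel3}) define a morphism
\[
\cy\longrightarrow\ft/W\times\ft/W\times{\rm Hom}(H_2(X,\ZZ),\CC^*).
\]
The target has function field $L$, and by Lemma \ref{lem-H2} it has the same dimension as $\cy$. The solutions found above show that the morphism is dominant.
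So the $L$-algebra $E$ defined by the relations is the function field of $\cy$, and it is finite over $L$. Each fixed point $p$ gives an $L$-embedding $\psi_p\colon E\to\Omega$ with $\psi_p(D_j)=\phi_p(D_j)$.

The characters $\phi_p$ of $QH\otimes L$ take distinct values on $(D_1,\dots,D_m)$, since this is true at $q=0$. Their number is $\dim_L(QH\otimes L)$.
So they embed $QH\otimes L$ in a product of copies of $\Omega$, and the $D_j$ generate $QH\otimes L$.
A polynomial in the $D_j$ over $L$ thus vanishes in $QH\otimes L$ if and only if it vanishes under all the $\phi_p$, that is, if and only if it vanishes in $E$.
This identifies $QH\otimes L$ with the subfield $E'=L[D_1,\dots,D_m]$ of $E$.

It remains to prove that $E'=E$. By (\ref{eq-rel3}), $y_\a\in E'$. Consider an embedding of $E$ in an algebraic closure of $\Omega$ which agrees with $\psi_p$ on $E'$.
By (\ref{eq-rel1}) and (\ref{eq-pi}), it sends $(\pi',\pi'')$ to $(\pi_\l(\hat y),\pi_\mu(\hat y))$ for some $\l\in Wa$ and $\mu\in Wb$.
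Taking constant terms in (\ref{eq-rel2}) gives $\l+\mu=\l_p+\mu_p$. Since $a$ and $b$ are independent, $\l=\l_p$ and $\mu=\mu_p$.
So the embedding is $\psi_p$. As the characteristic is zero, $E=E'$. \qed

\begin{ex}
{\em For $X=\oG$, the boundary divisors are indexed by $\D$, and (\ref{eq-rel2}) says that $D_\b=\b(\pi'+\pi'')$. The two Toda lattices are then coupled by
\[
q^{\a^\vee}=y_\a\prod_{\b\in\D}\b(\pi'+\pi'')^{\b(\a^\vee)},\qquad\a\in\D .
\]}
\end{ex}

\subsection{}
We now pass to non-equivariant invariants. Let $a_\g$ be the value of $A_\g$ at $\l=0$ and $z=1$. Thus $a_0=1$ and
$(\g,\g)\,a_\g=\sum_\a(\a^\vee,\a^\vee)\,a_{\g-\a^\vee}$. Following \cite{CCGGK}, the {\it quantum period} of $X$ is the generating series of the invariants
\[
n_d=\int_{[\overline M_{0,1}(X,d)]^{\rm vir}}\psi^{\,c_1(X)\cdot d-2}\,{\rm ev}^*[{\rm pt}],\qquad c_1(X)\cdot d\ge2 .
\]

Givental \cite{G2} in type $A$, and Rietsch \cite{R} in all types, gave integral solutions of the quantum Toda lattice. In a torus chart, their phase function is an explicit Laurent polynomial
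$f(x;y)$ in $\dim G/B$ variables $x$, which is polynomial in the $y_\a$. Integration over the compact torus gives the power series solution, so the constant term in $x$ of $f^k/k!$ is
$\sum_{2\rho(\g)=k}a_\g y^\g$. Fix any $f$ with this property. Regard cocharacters of $T$ as monomials $u^v$ on the dual torus, and put
\[
\mathcal W=f\bigl(x';(u^{\a^\vee})_{\a\in\D}\bigr)+f\bigl(x'';(u^{\a^\vee})_{\a\in\D}\bigr)+\sum_{j=1}^m u^{-v_j}.
\]
This is a Laurent polynomial in $2\dim G/B+\dim T=\dim G$ variables.

\begin{cor}\label{cor-period}
1) If some $d_j$ is negative, then $n_d=0$. Otherwise
\[
n_d=\frac1{\prod_jd_j!}\sum_{\g'+\g''=\g(d)}a_{\g'}\,a_{\g''}.
\]

2) For every $k\ge2$, the constant term of $\mathcal W^k$ is $k!\sum_{c_1(X)\cdot d=k}n_d$. Thus $\mathcal W$ is a mirror of $X$ in the sense of \cite{CCGGK}.
\end{cor}

{\bf Proof.} Expand $J_X|_p=I_p$ in powers of $1/z$ and set $a=b=0$. On the left, the coefficient of $q^d$ becomes $n_d\,z^{-c_1(X)\cdot d}$.
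On the right, $h_{d_j}(0)$ equals $z^{-d_j}/d_j!$ for $d_j\ge0$ and vanishes for $d_j<0$. This proves 1).

The constant term of $\mathcal W^k/k!$ is the sum of $a_{\g'}a_{\g''}/\prod_jd_j!$ over all $\g',\g''\in Q^\vee_+$ and $(d_j)\in\NN^m$ such that
$\g'+\g''=\sum d_jv_j$ and $2\rho(\g'+\g'')+\sum d_j=k$. By Lemma \ref{lem-H2}, the vectors $(d_j)\in\ZZ^m$ with $\sum d_jv_j\in Q^\vee$ correspond bijectively to the classes $d$.
So 2) follows from 1) and (\ref{eq-c1}). \qed

\begin{ex}
{\em Let $X=\oG$ with $G$ of type $A_2$, $B_2$ or $G_2$, and let $d$ be the coroot of the highest root. The recursion gives $a_d=2$, $3$ and $19/4$ respectively, and hence
$n_d=6$, $8$ and $18$. These numbers can be checked independently. The curves of class $d$ through a general point are minimal rational curves, and $n_d$ is the degree of the variety of their tangent directions.
By \cite{BF}, this variety is respectively the Segre variety $\PP^2\times\PP^2$, the second Veronese embedding of $\PP^3$, and the adjoint variety of $G_2$. Their degrees are $6$, $8$ and $18$.}
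\end{ex}

\section{Appendix}

We prove the property of tame series which was used in Proposition \ref{prop-tame} and Theorem \ref{thm-ring}. Statements of this kind are known, and are usually proved by stationary phase; see \cite{CG, Bro}.

Let $K$ be a field of characteristic zero. Let $F=\sum_{d\in\NN^s}F_d\,q^d$, with $F_0=1$ and $F_d\in K((z))$. Tameness, $\theta$ and $P(F)$ are defined as in $\S$\ref{sec-R}.
Thus $F$ is tame if and only if $z\theta\log F$ has no pole at $z=0$.

\begin{lem}\label{lem-tame}
Let $\ell_j\colon\ZZ^s\to\ZZ$ be finitely many linear forms, and let $u_j\in K$ be non-zero. If $F$ is tame, then so is
\[
\tilde F=\sum_dF_d\,q^d\prod_jh_{\ell_j(d)}(u_j).
\]
Moreover, $P(\tilde F)$ is obtained from $P(F)$ by the substitution
\[
q^d\longmapsto q^d\prod_j\bigl(u_j+\ell_j(P(\tilde F))\bigr)^{-\ell_j(d)} .
\]
\end{lem}

{\bf Proof.} Write $z\theta\log F=\sum_{d\ne0}P_d(z)\,q^d$, with $P_d(z)\in K[[z]]^s$. Then
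\[
z\,d\,F_d=\sum_{d'+d''=d}P_{d'}(z)\,F_{d''}.
\]
Multiply this by $\prod_jh_{\ell_j(d)}(u_j)$, and use (\ref{eq-cocycle}) in each term on the right. We get
\[
z\theta\tilde F=\sum_{d\ne0}P_d(z)\,q^d\,g_d(z\theta,z)\,\tilde F,\qquad\mbox{where}\quad g_d(\xi,z)=\prod_jh_{\ell_j(d)}\bigl(u_j+\ell_j(\xi)\bigr).
\]
Since the $u_j$ are non-zero, $g_d$ is a power series in $\xi\in K^s$ and $z$. Put $\tilde P=z\theta\log\tilde F$. Conjugation by $\tilde F$ carries the commuting operators $z\theta$ to $z\theta+\tilde P$. Hence
\begin{equation}\label{eq-app}
\tilde P=\sum_{d\ne0}P_d(z)\,q^d\,g_d(z\theta+\tilde P,z)\cdot1 .
\end{equation}
All these series converge $z$-adically modulo each power of the ideal $\fm=(q_1,\dots,q_s)$.

Suppose that $\tilde P$ has no pole at $z=0$ modulo $\fm^N$. This is clear for $N=1$. Then $g_d(z\theta+\tilde P,z)\cdot1$ has no pole modulo $\fm^N$.
Only $d\neq0$ occurs in (\ref{eq-app}), so $\tilde P$ has no pole modulo $\fm^{N+1}$. By induction, $\tilde F$ is tame.
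Finally, setting $z=0$ in (\ref{eq-app}) gives
\[
P(\tilde F)=\sum_{d\ne0}P_d(0)\,q^d\,g_d(P(\tilde F),0),
\]
and $g_d(\xi,0)=\prod_j(u_j+\ell_j(\xi))^{-\ell_j(d)}$. \qed

\end{document}
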